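\documentclass[11pt,reqno]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[in]{fullpage}
\usepackage{parskip}
\usepackage{hyperref}

\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\fBr}{\widehat{\mathrm{Br}}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\GL}{GL}
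\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Or}{O}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[subsection]{}
\numberwithin{equation}{subsection}

\begin{document}
\title{Selmer groups of elliptic curves at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjectures of Poonen--Rains and of Bhargava--Kane--Lenstra--Poonen--Rains predict the statistics of $n$-Selmer groups of elliptic curves over every global field, even when the characteristic $p$ divides $n$. Over $\F_q(t)$, in the large $q$ limit, they have been verified only for $p \nmid 2n$. We treat every $n$ in odd characteristic. We prove that in the large $q$ limit the average size is the predicted $\sum_{i \mid n} i$, and that the distribution tends to the predicted one as the height grows. In contrast, the conjecture of Poonen and Rains on higher moments is false at the characteristic. The main input is a big monodromy theorem for the flat cohomology $H^2(X, \Z_p(1))$ of elliptic surfaces.
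\end{abstract}

\maketitle

\section{Introduction}

\begin{pp}[The conjectures]\label{conj}
For an elliptic curve $E$ over a global field $K$, arithmetic duality exhibits $\Sel_p E$ as the intersection of two maximal isotropic subgroups of an adelic cohomology group of $E[p]$, see \cite{PR12}. If $p$ is the characteristic of $K$, the local factors are infinite flat cohomology groups, and the duality rests on the locally compact topologies studied in \cite{Ces15}. The description suggests that Selmer groups behave like intersections of random maximal isotropic submodules, at the characteristic no less than at other primes.

Namely, for a prime $\ell$, let $Z$ and $Z'$ be independent uniformly random maximal isotropic direct summands of the split quadratic module $\Z_\ell^{2N}$. As $N \to \infty$, the law of $(Z/\ell^e) \cap (Z'/\ell^e)$ converges to a law $P_{\ell^e}$, see \cite[Thm.~1.2]{BKLPR15}. For a general $n$, one defines $P_n$ by taking the primary parts to be independent subject to their ranks having a common parity, which is uniformly distributed. The following is conjectured in \cite[Conj.~1.1]{PR12} and \cite{BKLPR15} for every $K$, as $E$ varies over all elliptic curves ordered by height.
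\begin{enumerate}[label=(\arabic*)]
\item\label{c1} The group $\Sel_n E$ is distributed according to $P_n$.
\item\label{c2} The average of $\#\Sel_n E$ is $\sigma(n) := \sum_{i \mid n} i$.
\item\label{c3} For a prime $\ell$ and an $m \ge 0$, the average of $(\#\Sel_\ell E)^m$ is $\prod_{i=1}^m (\ell^i + 1)$.
\end{enumerate}
\end{pp}

\begin{pp}[Earlier work]
For $K = \F_q(t)$ and $\gcd(q, 2n) = 1$, Landesman \cite{Lan21} proved \ref{c2} in the limit $q \to \infty$. Feng, Landesman, and Rains \cite{FLR23} proved \ref{c1} and \ref{c3} in the limit in which first $q$ and then the height tend to infinity. These proofs use \'etale cohomology and import the monodromy from complex elliptic surfaces, so they do not apply if the characteristic divides $n$. The homological stability method of \cite{EL23} for quadratic twist families also needs $n$ to be invertible. At the characteristic, Achenjang \cite{Ach23} bounded the average size of $\Sel_2$ in characteristic $2$. We know of no earlier result on the distribution of $\Sel_p$ of all elliptic curves in characteristic $p$.
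\end{pp}

We remove the assumption $\gcd(q, n) = 1$ from the results on \ref{c1} and \ref{c2}.

\begin{thm}\label{main}
Fix an $n \ge 1$, let $q$ range over all odd prime powers, and let $E$ be uniformly distributed among the isomorphism classes of elliptic curves of height $d$ over $\F_q(t)$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{main-a} For every finite abelian group $B$,
\[
\lim_{d \to \infty}\ \limsup_{q \to \infty}\ \bigl| \Prob(\Sel_n E \simeq B) - P_n(B) \bigr| = 0.
\]
\item\label{main-b} For every $d \ge 4$, the average of $\#\Sel_n E$ tends to $\sigma(n)$ as $q \to \infty$.
\end{enumerate}
\end{thm}

The assumption cannot be removed from \ref{c3}, which is false as stated.

\begin{thm}\label{false}
Let $q$ be a power of an odd prime $p$ and let $m \ge 11$. The average of $(\#\Sel_p E)^m$ over the elliptic curves of height at most $d$ over $\F_q(t)$ tends to infinity as $d \to \infty$. It also tends to infinity if $d$ is a fixed positive multiple of $p$ and $q \to \infty$.
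\end{thm}

The key to Theorem \ref{main} is the following, whose terms are explained in \S\ref{flat}.

\begin{thm}\label{mono}
Let $p$ be odd and $d \ge 4$. For smooth ordinary Weierstrass surfaces $X$ of height $d$ in characteristic $p$, the primitive parts of $H^2(X, \Z_p(1))$ form a local system of unimodular orthogonal $\Z_p$-lattices $V$ of rank $10d - 2$. Its geometric monodromy group contains an element of determinant $-1$ and every isometry whose reduction lies in the commutator subgroup $\Omega(V/p)$ of $\Or(V/p)$.
\end{thm}

\begin{pp}[The method]
The lattice $V$ is the slope one part of crystalline cohomology, so it has no counterpart in a family over the complex numbers, and its rank is smaller than the $\ell$-adic rank $12d - 4$. We find its monodromy from two singular surfaces that are ordinary for elementary reasons. One has an $A_{9d-1}$ singularity and supplies a large connected set of vanishing cycles. The other is a Kummer surface and supplies a copy of $\SL_{d-1}(\F_p)$, thanks to a theorem of Achter and Pries. A short group-theoretic argument shows that these together generate a large group.

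The average size raises a second difficulty that is absent for $\ell \ne p$. On a nonordinary surface the Selmer group may have size about $q^{\nu}$ with $\nu > 0$. We show that this happens only in codimension at least $2\nu$, which suffices for the average. Frobenius twists show that no such estimate can save the high moments.
\end{pp}

\begin{rem}
Theorem \ref{main} concerns the large $q$ limit. We do not prove \ref{c1} or \ref{c2} for a fixed $q$. We also leave open characteristic $2$, base curves other than $\bP^1$, and the moments of order $2 \le m \le 10$ at the characteristic.
\end{rem}

\begin{pp}[The contents of the paper]
In \S\ref{flat} we construct $V$ and relate it to Selmer groups. In \S\ref{van} we prove a Picard--Lefschetz formula for it, and in \S\ref{big} we deduce Theorem \ref{mono}. The comparison with the conjectural law is carried out in \S\ref{rand}. Theorem \ref{main} is proved in \S\ref{limit}, and Theorem \ref{false} in \S\ref{twists}, which is independent of \S\S\ref{van}--\ref{limit}.
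\end{pp}

\begin{pp}[Notation and conventions]
Throughout, $p$ is an odd prime and $k := \ov{\F}_p$. Cohomology with coefficients in a group scheme is fppf cohomology, and $H^2(X, \Z_p(1)) := \varprojlim H^2(X, \mu_{p^e})$. A \emph{root} is a vector $\delta$ with $(\delta, \delta) = -2$, and its reflection is $s_\delta(x) := x + (x, \delta)\delta$. In \S\S\ref{flat}--\ref{limit} we assume that $d \ge 4$, and we set $g := d - 1$ and $N := 10d - 2$.
\end{pp}

\section{Flat cohomology of ordinary elliptic surfaces}\label{flat}

\begin{pp}[Weierstrass surfaces]\label{weier}
Let $A$ be the affine space over $\F_p$ of triples $a = (a_2, a_4, a_6)$ of binary forms of degrees $2d$, $4d$, and $6d$. Let $\sY \to A$ be the family of projective surfaces $Y_a \to \bP^1$ defined by
\[
y^2 = x^3 + a_2x^2 + a_4x + a_6.
\]
The fibers are smooth along the zero section, and elsewhere the equation can be solved for a coefficient of $a_6$. Thus, the total space $\sY$ is smooth over $\F_p$.

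We call $a$ \emph{minimal} if the generic fiber $E_a$ of $Y_a \to \bP^1$ is smooth and $Y_a$ has at most rational double points. This is an open condition. For a minimal $a$, we let $X_a$ be the minimal resolution of $Y_a$. Geometrically, $\Pic(X_a)$ is torsion free, the zero section $O$ and a fiber $F$ span a unimodular sublattice, and $\chi(\Omega^1_{X_a}) = -10d$.

The elliptic curves of \emph{height $d$} over $\F_q(t)$ are the $E_a$ for minimal $a \in A(\F_q)$. Two equations define isomorphic curves if and only if they differ by a substitution from a group of order $(q-1)q^{2d+1}$. The stabilizer of $a$ is $\Aut(E_a)$, which has order at most $12$ and is $\{\pm 1\}$ outside a proper closed subset of $A$. For these standard facts, see \cite{Ulm11} and \cite{Lan21}.

For every $a$, we have $H^1(Y_a, \cO) = 0$ and $\dim H^2(Y_a, \cO) = g$. We call $a$ \emph{ordinary} if Frobenius acts bijectively on $H^2(Y_a, \cO)$, which is again an open condition. We let
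\[
U \subset S \subset A
\]
be the opens where $S$ consists of the ordinary minimal $a$, and $U$ of those for which, in addition, $Y_a$ is smooth. Since $H^1(Y_a, \cO) = H^3(Y_a, \cO) = 0$, the formal Brauer groups $\fBr(Y_a)$ of \cite{AM77} form a smooth formal group of dimension $g$ over $A$. For a minimal $a$, the singularities of $Y_a$ are rational, so $Y_a$ and $X_a$ have the same $H^i(-, \cO)$ and the same formal Brauer group.
\end{pp}

\begin{lemma}\label{pinch}
Let $a = (a_2, 0, 0)$ with $a_2 \ne 0$, and let $C \to \bP^1$ be the double cover $z^2 = a_2$. Then $H^2(Y_a, \cO) \cong H^1(C, \cO)$ compatibly with Frobenius, and $\fBr(Y_a)$ is the formal Picard group of $C$.
\end{lemma}

\begin{proof}
The normalization $\wt{Y}$ of $Y_a$ is the $\bP^1$-bundle with the coordinate $z = y/x$. The conductor is $(x, y) = (z^2 - a_2)$, so there is an exact sequence
\[
0 \to \cO_{Y_a} \to \cO_{\wt{Y}} \oplus \cO_{\bP^1} \to \cO_C \to 0
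\]
whose middle term has no higher cohomology. This gives the first claim. The second follows from the analogous sequence of the sheaves $1 + \cO \otimes \mathfrak{n}$ for nilpotent algebras $\mathfrak{n}$.
\end{proof}

\begin{lemma}\label{examples}
\hfill
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{ex-A} There is an $a \in S(k)$ for which $Y_a$ has a single singular point, of type $A_{9d-1}$.
\item\label{ex-K} Let $E_0 \colon y^2 = x^3 + c_2x^2 + c_4x + c_6$ be an ordinary elliptic curve over $k$ with $c_2 \ne 0$. Let $u$ be a squarefree form of degree $2d$ such that the genus $g$ curve $C \colon z^2 = u$ is ordinary. Then $a = (c_2u, c_4u^2, c_6u^3)$ lies in $S$, the surface $Y_a$ has $2d$ singular points, all of type $D_4$, and $X_a$ is the minimal resolution of $(E_0 \times C)/\{\pm 1\}$.
\end{enumerate}
In particular, $S$ and $U$ are dense in $A$, and the generic $u$ as in \ref{ex-K} is ordinary.
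\end{lemma}

\begin{proof}
(a) Fix a squarefree $b \in k[t]$ of degree $d$ and consider $y^2 = x^3 + (bx + \epsilon)^2$ for $\epsilon \in k$. For $\epsilon = 0$, the curve of Lemma \ref{pinch} consists of two copies of $\bP^1$ that cross transversally at $d$ points. Frobenius is bijective on its $H^1(\cO)$, so the equation is ordinary for all but finitely many $\epsilon$.

For $\epsilon \ne 0$, the discriminant is a constant multiple of $4b^3 - 27\epsilon$. The fiber at $\infty$ is nodal, and the discriminant vanishes there to order $9d$, which gives an $A_{9d-1}$ singularity. At any other singular point, with $w := bx + \epsilon$, we have
\[
x^3 + w^2 = 3x^2 + 2bw = b'xw = 0.
\]
Neither $x$ nor $w$ vanishes, so $b' = 0$. If $p = 3$, then also $b = 0$, which is impossible. If $p > 3$, the equations force $4b^3 = 27\epsilon$ at a zero of $b'$, which excludes finitely many $\epsilon$.

(b) The curve $E_a$ is the twist of $E_0$ by $C \to \bP^1$. It has fibers of type $\mathrm{I}_0^*$ at the zeros of $u$, and $H^2(X_a, \cO) \cong H^1(E_0, \cO) \otimes H^1(C, \cO)$.

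For the last assertion about $u$, specialize $u$ to $b^2$. The density of $U$ follows from \S\ref{disc}.
\end{proof}

A related generic statement, the vanishing of the $\mu$-invariant, is studied in \cite{LLSTT21}.

\begin{prop}\label{lisse}
Let $R$ be a perfect $\F_p$-algebra and $X$ a smooth proper $R$-algebraic space whose geometric fibers are surfaces $X_a$ with $a \in S$. For $n = p^e$, there is a lisse sheaf $\cH_n$ of free $\Z/n$-modules of rank $10d$ on $\Spec R$, compatible with perfect base change, such that
\[
\mathbf{R}\Gamma(X, \mu_n) \cong \mathbf{R}\Gamma_{\text{\upshape\'et}}(\Spec R, \cH_n)[-2].
\]
Moreover, $d\log$ identifies $\cH_p \otimes_{\F_p} \cO$ with the vector bundle $H^1(X, \Omega^1)$.
\end{prop}

\begin{proof}
Since $X$ is reduced, $\mathbf{R}\Gamma(X, \mu_p) \cong \mathbf{R}\Gamma_{\text{\'et}}(X, \cO^\times/p)[-1]$. We use the exact sequence
\[
0 \to \cO^\times/p \xrightarrow{d\log} Z^1 \xrightarrow{\iota - c} \Omega^1 \to 0
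\]
of \cite[Ch.~0, \S2]{Ill79}, where $\iota$ is the inclusion of the closed forms and $c$ is the Cartier operator. The cokernel of $\iota$ and the kernel of $c$ are the sheaves $B^2$ and $B^1$ of exact forms. Through Frobenius, these are vector bundles that commute with perfect base change.

On a geometric fiber, Frobenius is bijective on every $H^i(\cO)$, so $B^1$ is acyclic. So is its Serre dual $B^2$. Hence both are acyclic over $R$. Thus, $\iota$ and $c$ induce isomorphisms on cohomology, and $\mathbf{R}\Gamma(X, \cO^\times/p)$ is the fiber of $1 - \varphi$ for the $p$-linear automorphism $\varphi := \iota c^{-1}$ of $\mathbf{R}\Gamma(X, \Omega^1)$.

On a geometric fiber, $H^0(\Omega^1)$ is spanned by its $\varphi$-invariants, which form the group $H^1(\mu_p) = \Pic[p] = 0$. By Serre duality, $H^2(\Omega^1) = 0$ as well. Therefore, $\mathbf{R}\Gamma(X, \Omega^1) \cong M[-1]$ for a projective $R$-module $M$ of rank $10d$. On the \'etale site of $R$, the map $1 - \varphi \colon M \to M$ is surjective, and its kernel $\cH_p$ is lisse with $\cH_p \otimes \cO \cong M$, see \cite[4.1.1]{Kat73}. The case of $p^e$ follows by induction from the sequences $1 \to \mu_{p^i} \to \mu_{p^{i+j}} \to \mu_{p^j} \to 1$.
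\end{proof}

\begin{pp}[The local system]\label{Vdef}
Perfection does not change the \'etale site, so Proposition \ref{lisse} gives a lisse $\Z_p$-sheaf on $U$. We divide it by the classes of $O$ and $F$, and we let $V$ be the stalk of the quotient at a geometric generic point $\ov{\eta}$. It is free of rank $N$.

The cup product of \cite{Mil76} is a symmetric $\Z_p$-valued pairing on $H^2(X_{\ov\eta}, \Z_p(1))$. It is invariant under $\pi_1(U)$ and extends the intersection pairing. Modulo $p$, it is the restriction of the Serre duality pairing on $H^1(\Omega^1)$. Hence it is perfect, and modulo $p$ it is locally constant in every family as in Proposition \ref{lisse}. We identify $V$ with the orthogonal complement of $O$ and $F$, and obtain $\pi_1(U) \to \Or(V)$. We let $G \subset \Or(V)$ be the image of $\pi_1(U_k)$.
\end{pp}

\begin{prop}\label{selmer}
For $n = p^e$ and $a \in U(\F_q)$ with Frobenius element $\gamma_a \in \Or(V)$, the curve $E_a$ has no torsion points over $\F_q(t)$, and
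\[
\Sel_n E_a \simeq \Ker(\gamma_a - 1 \mid V/n).
\]
\end{prop}

\begin{proof}
Set $X := X_a = Y_a$ and $K := \F_q(t)$. The fibers of $X \to \bP^1$ are integral, so $\Pic(X)/\langle O, F\rangle \cong E_a(K)$. For the same reason, a section $P \ne O$ has height $2d + 2(P \cdot O) > 0$, so $E_a(K)$ is torsion free. We also have $\Br(X) \cong \Sha(E_a)$, see \cite[Lecture 3, \S7]{Ulm11}. By the Kummer sequence, $H^2(X, \mu_n)/\langle O, F\rangle$ is therefore an extension of $\Sha(E_a)[n]$ by $E_a(K)/n$. So is $\Sel_n E_a$, and both extensions split because $E_a(K)/n$ is a free, hence injective, $\Z/n$-module. Finally, by Proposition \ref{lisse}, $H^2(X, \mu_n)/\langle O, F\rangle$ is the group of $\gamma_a$-invariants of $V/n$.
\end{proof}

\section{Vanishing cycles}\label{van}

In \S\S\ref{van}--\ref{big} we work over $k$. In this section, $n$ is a power of an odd prime. If $n$ is prime to $p$, we use smooth and proper base change in place of Proposition \ref{lisse}. If $p \mid n$, then every argument that involves the pairing is made with $n = p$.

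\begin{pp}[The discriminant]\label{disc}
A singular point of $Y_a$ has $y = 0$, and being singular at a given $(t, x)$ imposes three independent linear conditions on $a$. Hence the locus of singular surfaces is irreducible and proper. Two singular points lie in different fibers and impose six independent conditions. A degenerate Hessian is a further nontrivial condition at a singular point. Thus, $S \setminus U$ is an irreducible divisor, nonempty by Lemma \ref{examples}. Over its generic point $\xi$, the surface has one singular point, of type $A_1$.
\end{pp}

\begin{pp}[Specialization]\label{spec}
Let $s \in S$ be a point, not necessarily closed. Let $T$ be the spectrum of the integral closure of the Henselization $\cO^h_{S,s}$ in the algebraically closed field $\kappa(\ov\eta)$. It is perfect and strictly Henselian, and its closed point $\ov{s}$ has an algebraically closed residue field. The group $\Gamma_s := \Aut(T/\cO^h_{S,s})$ acts on $V$ through $G$, and it surjects onto $\Aut(\kappa(\ov s)/\kappa(s))$.

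By Artin's theorem \cite[Thms.~1--3]{Art74}, a family of surfaces with rational double points over an excellent Henselian local base has a simultaneous resolution after a finite surjective base change. Hence there is a smooth proper $T$-algebraic space $\sX \to \sY_T$ that is the minimal resolution on every fiber. Restriction gives isomorphisms
\[
H^2(X_{\ov\eta}, \mu_n) \xleftarrow{\ \sim\ } H^2(\sX, \mu_n) \xrightarrow{\ \sim\ } H^2(X_{\ov s}, \mu_n),
\]
by which we identify these groups. We let $\Lambda = \bigoplus_z \Lambda_z$ be the root lattice spanned by the exceptional curves of $X_{\ov s}$, where $z$ runs over the singular points of $Y_{\ov s}$.
\end{pp}

\begin{lemma}\label{transport}
Let $\sX$ and $\sX'$ be simultaneous resolutions over $T$. If $x \in H^2(\sX, \mu_n)$ and $x' \in H^2(\sX', \mu_n)$ agree on $X_{\ov\eta}$, then their restrictions to $X_{\ov s}$ differ by an element of the image of $\Lambda$. Consequently, $\Gamma_s$ acts on $H^2(X_{\ov s}, \mu_n)/\Lambda$ through the natural action of $\Aut(\kappa(\ov s)/\kappa(s))$.
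\end{lemma}

\begin{proof}
The resolutions, the classes, and their generic equality descend to a finite normal $\cO^h_{S,s}$-subalgebra of $\cO(T)$. We base change to a complete discrete valuation ring $R$ that dominates this subalgebra and has an algebraically closed residue field. By Proposition \ref{lisse}, enlarging the residue field is harmless.

The smooth locus $\sU$ of $\sY_R \to \Spec R$ is open in both $\sX_R$ and $\sX'_R$. It is regular, and its closed fiber is an integral principal divisor. Restriction to the generic fiber is therefore bijective on $\Pic$ and injective on $\Br$, hence injective on $H^2(-, \mu_n)$. Thus, $x$ and $x'$ agree on $\sU$, and so on the complement $X^\circ$ of the exceptional curves in $X_{\ov s}$. The map $\Br(X_{\ov s}) \to \Br(X^\circ)$ is injective, and $\Pic(X^\circ) = \Pic(X_{\ov s})/\Lambda$. Hence the kernel of $H^2(X_{\ov s}, \mu_n) \to H^2(X^\circ, \mu_n)$ is the image of $\Lambda$. For the last claim, take $\sX'$ to be the transport of $\sX$ by an element of $\Gamma_s$.
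\end{proof}

\begin{prop}\label{PL}
Let $s = \xi$, and let $\delta$ be the class of the exceptional curve. The image of the inertia subgroup of $\Gamma_\xi$ in the automorphism group of $H^2(X_{\ov\eta}, \mu_n)$ is $\{1, s_\delta\}$.
\end{prop}

\begin{proof}
By Lemma \ref{transport}, another choice of $\sX$ changes our identification by an isometry that preserves $\pm\delta$. So we may use any simultaneous resolution.

Over $\cO^{sh}_{S,\xi}$, the family is \'etale locally at the singular point $z$ given by $u_1u_2 = w^2 - h$. The element $h$ is a uniformizer because $\sY$ is regular. Blowing up $(u_1, w \mp \sqrt{h})$ gives two simultaneous resolutions $\sX^\pm$ over $\cO^{sh}_{S,\xi}[\sqrt{h}]$. In particular, the inertia elements that fix $\sqrt{h}$ act trivially.

An inertia element $\tau$ with $\tau\sqrt{h} = -\sqrt{h}$ exchanges $\sX^+$ and $\sX^-$. For a class $x$, we thus get classes $x^\pm \in H^2(\sX^\pm, \mu_n)$ that agree generically and restrict to $\tau x$ and $x$ on the closed fiber. By Lemma \ref{transport}, $\tau x - x$ is a multiple of $\delta$. It remains to prove that $(\tau x, \delta) = -(x, \delta)$, that is, that $x^+$ and $x^-$ have opposite degrees on the exceptional curves.

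We pass to a ring $R$ as in the proof of Lemma \ref{transport}, so that $x^+ = x^-$ on $\sU$. Let $Z$ be the spectrum of the completed local ring of $\sY_R$ at $z$, and let $Z^\pm \to Z$ be the pullbacks of $\sX^\pm$. These are regular schemes, proper over $Z$, with closed fiber $\bP^1$.

We claim that $H^2(Z^\pm, \mu_n) = \Pic(Z^\pm)/n$. Indeed, a $\mu_n$-gerbe over $Z^\pm$ has a twisted line bundle over the closed fiber, by Tsen's theorem. This bundle lifts to all the thickenings because coherent $H^2$ vanishes on a curve. The lift algebraizes by the existence theorem for proper stacks \cite{Ols05}.

The exceptional curves have codimension $2$, so $\Pic(Z^+) \cong \Pic(Z \setminus z) \cong \Pic(Z^-)$. These groups are infinite cyclic and are generated by the divisor $u_1 = w - \sqrt{h} = 0$, whose degrees on the two exceptional curves are $-1$ and $1$. Since $\Pic(Z \setminus z)/n$ injects into $H^2(Z \setminus z, \mu_n)$, where $x^+$ and $x^-$ agree, their degrees are opposite.
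\end{proof}

\begin{pp}[The vanishing cycles]
We let $\Phi \subset V/p$ be the set of roots $\pm\delta$ given by Proposition \ref{PL} for all the places of $\kappa(\ov\eta)$ above $\xi$. These places are conjugate, so $G$ acts transitively on $\Phi/\{\pm 1\}$. The reflections in the elements of $\Phi$ lie in the image $\ov{G} \subset \Or(V/p)$ of $G$.
\end{pp}

\begin{prop}\label{roots}
For $s \in S$ and each singular point $z$ of $Y_{\ov s}$, there is a set $\Phi_z$ of roots of $\Lambda_z$ that spans $\Lambda_z \otimes \Q$ and whose image in $V/p$ lies in $\Phi$. The group $\Gamma_s$ permutes the subspaces of $V/p$ spanned by the $\Phi_z$ as it permutes the points $z$.
\end{prop}

\begin{proof}
Let $\xi' \in T$ lie above $\xi$. We specialize the exceptional curve of $\sX_{\xi'}$ to $X_{\ov s}$ along a valuation ring. The result is an effective divisor $\delta_{\xi'}$ of self-intersection $-2$. It is contracted to the specialization $z(\xi')$ of the singular point of $Y_{\xi'}$, so it is a root of $\Lambda_{z(\xi')}$. Chern classes are compatible with specialization. By Proposition \ref{PL}, the inertia group of $\xi'$ therefore acts through the reflection in $\delta_{\xi'}$, for every $n$.

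We set $\Phi_z := \{\delta_{\xi'} : z(\xi') = z\}$. An element $\gamma \in \Gamma_s$ conjugates the inertia group of $\xi'$ into that of $\gamma\xi'$, and $z(\gamma\xi') = \gamma z(\xi')$. This gives the last claim.

For the spanning claim, we use an odd prime $\ell \ne p$. By purity of the branch locus, the inertia groups of the $\xi'$ topologically generate the image of $\pi_1(U \times_S \Spec \cO^{sh}_{S,s})$ in the $\ell$-adic representation. The invariants of this group in $H^2(X_{\ov\eta}, \Q_\ell(1))$ thus form the orthogonal complement of the $\delta_{\xi'}$.

On the other hand, $\sY_S \to S$ is proper with a smooth source. By the local invariant cycle theorem, every invariant class comes from $H^2(Y_{\ov s}, \Q_\ell(1))$, see \cite[6.2.9]{BBD82}. (In positive characteristic this follows in the same way from the decomposition theorem \cite[5.3.8, 5.4.5]{BBD82}.) Such classes are orthogonal to $\Lambda$, so the $\delta_{\xi'}$ span $\Lambda \otimes \Q$.
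\end{proof}

\section{The monodromy group}\label{big}

We call a set of roots \emph{connected} if it is not a union of two nonempty mutually orthogonal subsets.

\begin{lemma}\label{conn}
The set $\Phi$ is connected, and the restriction of the pairing to its span has rank at least $9d - 2$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{roots} to the point of Lemma \ref{examples}\ref{ex-A}. Roots that span $A_{9d-1} \otimes \Q$ are the edges of a connected graph on $9d$ vertices. Hence they generate $A_{9d-1}$ and remain connected modulo $p$. The Cartan matrix of $A_{9d-1}$ has corank at most $1$ modulo $p$. Thus, some connected component of $\Phi$ spans a subspace on which the pairing has rank at least $9d - 2$. The group $G$ permutes the components transitively, and they are mutually orthogonal. Since $2(9d - 2) > N$, there is only one.
\end{proof}

\begin{lemma}\label{kummer}
There is an orthogonal decomposition $V/p = D \oplus (W \oplus W^*)$, where $W$ and $W^*$ are dual isotropic subspaces of dimension $g$, such that
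\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{ku-a} $D$ is spanned by elements of $\Phi$;
\item\label{ku-b} $\ov{G}$ contains $\SL(W)$, acting trivially on $D$ and naturally on $W \oplus W^*$.
\end{enumerate}
Moreover, some element of $G$ is trivial modulo $p$ but not modulo $p^2$.
\end{lemma}

\begin{proof}
Let $s \in S$ be given by Lemma \ref{examples}\ref{ex-K} for a fixed $E_0$ and the generic form $u$, so that $\Lambda = D_4^{\oplus 2d}$. The subspace $D := \Lambda/p$ of $V/p$ is nondegenerate. Roots that span $D_4 \otimes \Q$ generate a sublattice of index $1$ or $2$. Thus, Proposition \ref{roots} gives \ref{ku-a} and shows that $\Gamma_s$ acts on $D$ through the wreath product $\Or_4(\F_p) \wr \mathfrak{S}_{2d}$.

By \cite[II.5.14]{Ill79}, $H^2(X_{\ov s}, \Z_p(1))$ is the subgroup of crystalline $H^2$ on which Frobenius acts as $p$. The surface $X_{\ov s}$ is the quotient by $\{\pm 1\}$ of the blowup of $E_0 \times C$ at $8d$ points. Since $p$ is odd, its crystalline $H^2$ is the direct sum of $H^1_{\mathrm{cris}}(E_0) \otimes H^1_{\mathrm{cris}}(C)$ and the span of $O$, $F$, and $\Lambda$. Both curves are ordinary. The slope one part of the tensor product is therefore the sum of the two products of a slope $0$ part with a slope $1$ part. As $E_0$ is defined over $k$, Lemma \ref{transport} gives a $\Gamma_s$-equivariant isomorphism
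\[
V/(\Lambda \otimes \Z_p) \cong \mathbf{W} \oplus \mathbf{W}^*, \qquad \text{where} \quad \mathbf{W} := H^1_{\text{\'et}}(C, \Z_p) \simeq \Z_p^g.
\]
Its reduction modulo $p$ defines a decomposition $D^\perp = W \oplus W^*$.

Achter and Pries proved that in odd characteristic the geometric $p$-adic monodromy group of the ordinary locus of the moduli stack of hyperelliptic curves of genus $g$ is $\GL_g(\Z_p)$, see \cite[Prop.~5.4]{AP11}. The space of squarefree $u$ maps to this stack smoothly and with geometrically connected fibers. Hence $\Gamma_s \to \GL(\mathbf{W})$ is surjective.

Let $\Gamma' \subset \Gamma_s$ be the kernel of the action on $D$. Its image in $\GL(W)$ is normal, so it is either central or contains $\SL(W)$. In the first case, the simple group $\PSL_g(\F_p)$ would be a subquotient of $\Or_4(\F_p)$ or of $\mathfrak{S}_{2d}$. This is impossible because $p^{g(g-1)/2}$ divides neither the order of $\Or_4(\F_p)$ nor $(2g+2)!$ when $g \ge 3$. We obtain \ref{ku-b}. The invariance of the pairing under $\SL(W)$ forces $W$ and $W^*$ to be isotropic and dual.

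Finally, the image of $\Gamma'$ in $\GL(\mathbf{W})$ is normal and is not central modulo $p$. By taking commutators with elements of $1 + p\,\mathrm{End}(\mathbf{W})$, we find in it an element that is trivial modulo $p$ but not modulo $p^2$. A preimage in $\Gamma'$ acts trivially on $D$ and on $D^\perp$, as required.
\end{proof}

\begin{lemma}\label{span}
The set $\Phi$ spans $V/p$.
\end{lemma}

\begin{proof}
By Lemma \ref{kummer}, $\Phi^\perp$ is an $\SL(W)$-submodule of $W \oplus W^*$. Since $g \ge 3$, the modules $W$ and $W^*$ are irreducible and nonisomorphic. If $\Phi^\perp \ne 0$, then it contains one of them, say $W$. Then $\Phi \subset D \oplus W$, on which the pairing has rank $8d < 9d - 2$. This contradicts Lemma \ref{conn}.
\end{proof}

The next argument is in the spirit of the theory of vanishing lattices, for which see \cite{Bea86}.

\begin{prop}\label{group}
The group $\ov{G}$ contains $\Omega(V/p)$.
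\end{prop}

\begin{proof}
For an isotropic vector $v \ne 0$ and a $w \in v^\perp$, consider the Eichler transformation
\[
\varepsilon_{v,w}(x) := x + (x, v)w - (x, w)v - \tfrac12 (w, w)(x, v)v.
\]
It is additive in $w$, so $M_v := \{w \in v^\perp : \varepsilon_{v,w} \in \ov{G}\}$ is a subspace that contains $v$. It is stable under the stabilizer of $v$ in $\ov{G}$. Applying this to $s_\delta$, we see that
\begin{equation}\label{absorb}
\text{if $\delta \in \Phi$ is orthogonal to $v$ but not to $M_v$, then $\delta \in M_v$.}
\end{equation}
We will show that $M_v = v^\perp$ for every nonzero $v \in W$. For such a $v$ and a $w \in W^* \cap v^\perp$, the map $\varepsilon_{v,w}$ is a transvection in $\SL(W)$. Hence $W^* \cap v^\perp \subset M_v$.

By Lemma \ref{span}, there is a $\delta \in \Phi$ whose components $(\delta_0, w, w^*) \in D \oplus W \oplus W^*$ have $w \ne 0$. Since $g \ge 3$, we may choose a $v \in W$ that is orthogonal to $w^*$ and is not a multiple of $w$. Then $\delta$ is orthogonal to $v$ but not to $W^* \cap v^\perp$. By \eqref{absorb}, $\delta \in M_v$, and hence $\delta_0 + w \in M_v$. The stabilizer of $v$ in $\SL(W)$ fixes $\delta_0$ and is transitive on $W \setminus \F_p v$. By taking differences, we get $W \subset M_v$.

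The group $\SL(W)$ is transitive on $W \setminus 0$ and trivial on $D$. Therefore, there is a subspace $D' \subset D$ such that, with $V' := D' \oplus W \oplus W^*$,
\[
M_v = V' \cap v^\perp \qquad \text{for every nonzero $v \in W$.}
\]
Let $\delta \in \Phi$ not be orthogonal to $V'$. Since $W \cap V'^\perp = 0$, the vectors $v \in W$ with $\delta \in V'^\perp + \F_p v$ lie on a single line. As $\dim (W \cap \delta^\perp) \ge 2$, there is a nonzero $v \in W \cap \delta^\perp$ for which $\delta \notin V'^\perp + \F_p v = M_v^\perp$. By \eqref{absorb}, $\delta \in V'$.

Thus, every element of $\Phi$ lies in $V'$ or in $V'^\perp$. Since $\Phi$ is connected and spans $V/p$, we conclude that $V' = V/p$. So $M_v = v^\perp$ for every nonzero $v \in W$, and by symmetry also for every nonzero $v \in W^*$. The Eichler transformations attached to the two vectors of a hyperbolic pair generate $\Omega(V/p)$.
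\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
By Proposition \ref{PL}, $\ov{G}$ contains a reflection. Thanks to Proposition \ref{group}, it remains to show that $G$ contains the kernel $K_1$ of $\Or(V) \to \Or(V/p)$. The Frattini quotient of the pro-$p$ group $K_1$ is its image modulo $p^2$, which is $\mathfrak{so}(V/p)$. This is an irreducible $\Omega(V/p)$-module because $p$ is odd and $N \ge 5$. The image of $G \cap K_1$ in it is a submodule, nonzero by Lemma \ref{kummer}. Hence the closed subgroup $G \cap K_1$ is all of $K_1$.
\end{proof}

\section{Fixed vectors of a random isometry}\label{rand}

We let $\wt{\Omega} \subset \Or(V)$ be the preimage of $\Omega(V/p)$, which has index $4$. An isometry $\gamma$ satisfies $\det \gamma = (-1)^{N - \dim \Ker(\gamma - 1 \mid V/p)}$. Hence the parity of this dimension is constant on each coset of $\wt\Omega$; we call it the \emph{parity of the coset}. The results of this section are variants of those of \cite{FLR23}, where the rank is $12d - 4$. The use of moments together with parity goes back to \cite{HB94}.

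\begin{lemma}\label{unique}
For $r \in \{0, 1\}$, exactly one probability law on the integers $j \ge 0$ with $j \equiv r \bmod 2$ satisfies
\[
\textstyle \sum_j \Prob(j)\, p^{mj} = M_m := \prod_{i=1}^m (1 + p^i) \qquad \text{for all $m \ge 0$.}
\]
It is the law of the dimension under $P_p$, conditioned on the parity $r$.
\end{lemma}

\begin{proof}
By \cite[Prop.~2.6]{PR12}, the dimension under $P_p$ has the generating function
\[
\textstyle \prod_{i \ge 0} (1 + p^{-i}z)/(1 + p^{-i}).
\]
It takes the value $M_m$ at $p^m$ and vanishes at $-p^m$, which gives the existence and the last claim.

Any law with these moments has $\Prob(j) \le M_j\, p^{-j^2} = O(p^{-j(j-1)/2})$. Let $c_i$ be the difference of the masses of two such laws at $2i + r$. Then $h(z) := \sum c_i z^i$ is entire and vanishes at every $p^{2m}$. The bound on the masses gives
\[
\textstyle \log_p \max_{|z| = p^{2m}} |h(z)| \le m^2/2 + O(m).
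\]
If $h \ne 0$, then Jensen's formula bounds the left side from below by $m^2 - O(1)$. Hence $h = 0$.
\end{proof}

\begin{prop}\label{model}
Let $\gamma$ be uniformly distributed in a coset of $\wt\Omega$ of parity $r$, and let $n = p^e$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{mo-a} As $d \to \infty$, the law of $\Ker(\gamma - 1 \mid V/n)$ converges, uniformly in the coset, to $P_n$ conditioned on the rank having parity $r$.
\item\label{mo-b} The expected size of $\Ker(\gamma - 1 \mid V/n)$ is $\sigma(n)$.
\end{enumerate}
\end{prop}

\begin{proof}
On a finite $\Or(V)$-set, the expected number of fixed points of $\gamma$ is the number of those $\wt\Omega$-orbits that the coset preserves. If the stabilizer of every point contains the orthogonal group of a unimodular plane, then it meets every coset. In that case the expected number is the number of $\Or(V)$-orbits.

For \ref{mo-b}, Witt's theorem shows that the orbits on the elements of $V/n$ of order $p^i$ correspond to the norms in $\Z/p^i$ of primitive vectors of $V/p^i$. There are $\sum_{i=0}^e p^i = \sigma(n)$ orbits in all.

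For \ref{mo-a}, we first take $n = p$. If $N \ge 2i + 2$, the orbits on linearly independent $i$-tuples in $V/p$ correspond to the $p^{i(i+1)/2}$ Gram matrices. For $N \ge 2m + 2$, the expected number of fixed $m$-tuples is thus
\[
\textstyle \sum_{i=0}^m \binom{m}{i}_{\!p}\, p^{i(i+1)/2} = M_m,
\]
by the $q$-binomial theorem. Since all the moments are eventually constant, the laws are tight and every limit point has the moments $M_m$. Lemma \ref{unique} gives convergence in total variation.

For a general $e$, let $V^-$ be $V$ with the negated form. In the split module $V \oplus V^-$ of rank $2N$, the graph $Z$ of $\gamma$ and the diagonal $Z'$ are maximal isotropic direct summands, and
\[
\Ker(\gamma - 1 \mid V/n) \cong (Z/n) \cap (Z'/n).
\]
Every maximal isotropic lift of $Z/p$ is the graph of an isometry, which lies in the same coset. So, given $Z/p$, the summand $Z$ is uniformly distributed among the lifts, exactly as in \S\ref{conj}. The stabilizer of $Z'$ is transitive on the subspaces $Z/p$ that meet $Z'/p$ in a given dimension $j$. Hence the conditional law of $(Z/n) \cap (Z'/n)$ given $j$ is the same in our model and in the rank $2N$ model of \S\ref{conj}. The claim now follows from the case $n = p$.
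\end{proof}

\section{The large $q$ limit}\label{limit}

For the average size, we need to control the equations outside $U$. We fix $n = p^e$, and for a point $a \in A$ we let $\nu(a)$ be the dimension of the kernel of multiplication by $n$ on $\fBr(Y_a)$.

\begin{lemma}\label{codim}
An irreducible subvariety $Z \subset A$ with generic point $\zeta$ has codimension at least $2\nu(\zeta)$.
\end{lemma}

\begin{proof}
The Hilbert--Samuel function of $\fBr(Y_a)[n]$ is upper semicontinuous in $a$, so $\nu$ does not decrease under specialization. Geometrically, $Y_a$ is unchanged by the scaling $a_i \mapsto \lambda^i a_i$. We may therefore replace $Z$ by the closure of $\G_m \cdot Z$ and assume that $Z$ is closed and contains the origin. Then $Z$ meets the linear subspace $L := \{a_4 = a_6 = 0\}$, and a component of $Z \cap L$ has codimension in $L$ at most that of $Z$ in $A$. It suffices to bound the codimension of this component, so we may work in $L$.

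The origin has codimension $2d + 1 > 2g$ in $L$. Suppose that $a_2 \ne 0$ has geometric roots of multiplicities $m_1, m_2, \dotsc$. By Lemma \ref{pinch}, $\fBr(Y_a)$ is the formal Picard group of $z^2 = a_2$. The identity component of the Picard scheme of this curve is an extension of a semiabelian variety by a unipotent group of dimension $\sum_i \lfloor (m_i - 1)/2 \rfloor$. Hence $2\nu(a) \le \sum_i (m_i - 1)$. The right side is the codimension in $L$ of the locus of forms with these multiplicities.
\end{proof}

\begin{prop}\label{boundary}
For fixed $d$ and $n = p^e$, the sum of $\#\Sel_n E_a$ over the minimal $a$ in the set of $\F_q$-points of a fixed proper closed subset of $A$ is $O(q^{\dim A - 1})$.
\end{prop}

\begin{proof}
By Noetherian induction, it suffices to bound the sum over some dense open of an irreducible subvariety $Z$ of the minimal locus, of codimension $c \ge 1$. We may shrink $Z$ and replace it by a finite radicial cover, which does not affect $\F_q$-points. We may thus assume that the $X_a$ form a smooth projective family $f \colon X \to Z$.

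By the generic representability theorem of Bragg and Olsson \cite{BO21}, the sheaves $R^if_*\mu_n$ are represented by group schemes of finite type over a dense open of the reduced base $Z$. We shrink $Z$ so that this holds and so that the fibers of $H := R^2f_*\mu_n$ have constant dimension. The Picard schemes of the fibers of $f$ are \'etale and torsion free, so $R^1f_*\mu_n = 0$. By the Leray and Kummer sequences, we then have $H^2(X_a, \mu_n) = H_a(\F_q)$ for $a \in Z(\F_q)$, and the formal completion of a geometric fiber of $H$ is $\fBr[n]$. The fibers of $H$ therefore have dimension $\nu := \nu(\zeta)$, where $\zeta$ is the generic point of $Z$.

Now $\Sha(E_a)[n] \cong \Br(X_a)[n]$ is a quotient of $H_a(\F_q)$, and the rank of $E_a$ is at most $12d$. Hence $\#\Sel_n E_a = O(q^\nu)$, and the sum over $Z(\F_q)$ is $O(q^{\dim A - c + \nu})$. By Lemma \ref{codim}, $c \ge \max(1, 2\nu) \ge \nu + 1$.
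\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $q$ prime to $n$, the claims are \cite[Thm.~1.1]{FLR23} and \cite[Thm.~1.2]{Lan21}. So we may assume that $q$ ranges over the powers of a fixed odd prime $p \mid n$. We write $n = p^en'$ with $p \nmid n'$. The size of $\Sel_{n'}$ is bounded in terms of $d$ and $n'$. By \S\ref{weier} and Proposition \ref{boundary}, up to an error $O(q^{-1})$ we may compute both the probability and the average over $a \in U(\F_q)$.

Suppose first that $n' = 1$. By the Chebotarev density theorem for the geometrically connected $U$, the elements $\gamma_a \bmod n$ equidistribute as $q \to \infty$ in a coset of $G \bmod n$ that depends on $q$. By Theorem \ref{mono}, this coset is a union of cosets of $\wt\Omega$, half of which have each parity. Propositions \ref{selmer} and \ref{model} give both claims.

In general, we may assume for \ref{main-a} that $n'$ has an odd prime factor $\ell$, since $P_n$ is compatible with passage to divisors of $n$. By \cite[Thm.~4.4]{Lan21} and \cite{FLR23}, the group $\Sel_{n'}E_a$ consists of the Frobenius invariants of an orthogonal $\Z/n'$-local system of rank $12d - 4$. Its geometric monodromy group $G'$ contains the commutator subgroup of the orthogonal group. The noncyclic composition factors of $G'$ are thus simple orthogonal groups in characteristics other than $p$.

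Consider the joint geometric monodromy group inside $(G \bmod p^e) \times G'$. By Goursat's lemma, its intersection with the first factor is a normal subgroup whose quotient is a quotient of $G'$. Hence the reduction modulo $p$ of this normal subgroup contains $\Omega(V/p)$. By taking commutators with $K_1$ and arguing as in the proof of Theorem \ref{mono}, we see that it contains $\wt\Omega \bmod p^e$.

Consequently, given the prime-to-$p$ Frobenius class and $\det \gamma_a$, the element $\gamma_a \bmod p^e$ equidistributes in a union of cosets of $\wt\Omega$ of a single parity. By Proposition \ref{model}\ref{mo-b}, the average size is asymptotically $\sigma(p^e)$ times that of $\Sel_{n'}$. This proves \ref{main-b}.

For \ref{main-a}, it remains to identify the parity. The corank of the $\ell^\infty$-Selmer group has the parity of the analytic rank for every prime $\ell$, including $\ell = p$, by \cite{TY14}. The Cassels--Tate pairing and the absence of torsion in Proposition \ref{selmer} then give
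\[
\dim_{\F_p} \Sel_p E_a \equiv \dim_{\F_\ell} \Sel_\ell E_a \bmod 2.
\]
By Proposition \ref{model}\ref{mo-a}, the conditional law of $\Sel_{p^e}$ given $\Sel_{n'}$ thus converges to the one prescribed by $P_n$. The law of $\Sel_{n'}$ converges to $P_{n'}$ by \cite[Thm.~1.1]{FLR23}.
\end{proof}

\section{Frobenius twists}\label{twists}

Selmer groups are known to grow under Frobenius twists, see \cite{Ulm91} and especially \cite{Tan23}. We prove the simple lower bound that we need, and then compare it with the number of twists.

\begin{lemma}\label{grow}
Let $E_0$ be a semistable elliptic curve of height $d_0 \ge 1$ over $K = \F_q(t)$ with $b$ places of bad reduction. Its Frobenius twist $E := E_0^{(p)}$ is semistable of height $pd_0$, and
\[
\#\Sel_p E \ge q^{(p-1)d_0}\, p^{-b}.
\]
\end{lemma}

\begin{proof}
Raising the coefficients of a minimal equation to the $p$-th power gives a minimal semistable equation for $E$. Let $J$ be the Cartier dual of the kernel of Frobenius on the smooth locus of the Weierstrass model of $E_0$ over $\bP^1$. It is finite flat of order $p$, and it is \'etale at the bad places. At the good places, it is the kernel of the Verschiebung $E \to E_0$. By \cite[Prop.~1.1]{AMi76}, there is an exact sequence of fppf sheaves
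\[
0 \to J \to \cO(d_0) \to \cO(pd_0) \to 0,
\]
so $\#H^1(\bP^1, J) \ge q^{(p-1)d_0}$.

The map $H^1(\bP^1, J) \to H^1(K, J)$ is injective because $J$ is finite and $\bP^1$ is normal. The map $H^1(K, J) \to H^1(K, E[p])$ is injective because $E[p]/J$ is infinitesimal. At a good place $v$, the image of $H^1(\cO_v, J)$ in $H^1(K_v, E)$ vanishes by Lang's theorem. At a bad place, $\#H^1(\cO_v, J) \le p$. Hence a subgroup of $H^1(\bP^1, J)$ of index at most $p^b$ injects into $\Sel_p E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{false}]
An equation of height $d_0 \ge 1$ is minimal and semistable if its cubic has a triple root over no point of $\bP^1$. For $p = 3$, this means that $a_2$ and $a_4$ have no common zero. For $p > 3$, it means that $a_4$ and $a_6$ have none, once $x$ is translated to make $a_2 = 0$. The proportion of such equations is $(1 - q^{-1})(1 - q^{-2}) > 1/2$.

By the count in \S\ref{weier}, which is valid for every height, there are thus $\gg q^{10d_0 + 1}$ semistable curves of height $d_0$. There are $\ll q^{10d + 1}$ curves of height at most $d$. The implied constants are absolute. The semistable curves have nonconstant $j$-invariants, so their Frobenius twists are pairwise nonisomorphic.

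We take $d_0 := \lfloor d/p \rfloor$. By Lemma \ref{grow}, the average of $(\#\Sel_p E)^m$ is
\[
\gg q^{10(d_0 - d) + m(p-1)d_0}\, p^{-mb} = q^{(m - 10)(p-1)d_0 - 10(d - pd_0)}\, p^{-mb},
\]
where $b$ is the largest number of places in the support of an effective divisor of degree $12d_0$. For a fixed $q$, we have $b = O(d_0/\log d_0)$. For a fixed $d$, we have $b \le 12d_0$. Both claims follow.
\end{proof}

\begin{rem}
In \cite{PR12} the curves are ordered by the heights of their coefficients in $K$. The conjecture fails for this ordering too. There are $O(q^{10D})$ Weierstrass equations whose coefficients are rational functions of degree at most $D$. Among them is a Frobenius twist as in Lemma \ref{grow} with $d_0 = \lfloor D/6p \rfloor$, for which $\#\Sel_p E \ge q^{D/9 - o(D)}$. Hence the $m$-th moment is infinite for every $m > 90$.
\end{rem}

\end{document}
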